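\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[width=160mm,top=30mm,bottom=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pt}{\partial}
\newcommand{\ld}{\lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Soliton resolution near the ground state for the energy-critical and the mass-energy double critical NLS in high dimensions}
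\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sharp scattering thresholds are known for the focusing energy-critical NLS and for the focusing-focusing mass-energy double critical NLS. We determine what happens to solutions that stay near the obstruction to scattering, in the energy space and without symmetry. For $d\geq7$, every solution that remains $\dot H^1$-close to the orbit of the Aubin--Talenti function, and has small mass in the double critical case, is asymptotically the sum of one modulated soliton and a free wave. For $d\geq9$ such a solution is global and the scale and velocity of the soliton converge, so there is no type II blow-up near the ground state. For radial solutions of the energy-critical equation these two statements hold for $d\geq5$ and $d\geq7$, respectively. As a consequence we obtain soliton resolution for the energy-critical NLS when the energy and the kinetic energy exceed those of the ground state by a small amount. The proof rests on two facts: the linearized operator has no nonzero real eigenvalue in any dimension, and its endpoint Strichartz estimate survives arbitrary slow changes of scale, phase and position.
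\end{abstract}

\section{Introduction and main results}

This paper is about the long time behavior of solutions to
\begin{equation}\label{NLS}\tag{NLS}
i\pt_tu+\Delta u+\mu|u|^{q-1}u+|u|^{p-1}u=0,\qquad q=1+\tfrac4d,\quad p=1+\tfrac4{d-2},
\end{equation}
on $\R\times\R^d$, with $\mu\in\{0,1\}$. For $\mu=0$ this is the focusing energy-critical NLS, posed in $\cE=\dot H^1$. For $\mu=1$ it is the focusing-focusing mass-energy double critical NLS, posed in $\cE=H^1$. The flow conserves the mass $M(u)=\|u\|_2^2$, when it is finite, and the Hamiltonian
\[
H(u)=H^*(u)-\frac{\mu}{q+1}\|u\|_{q+1}^{q+1},\qquad H^*(u)=\frac12\|\nabla u\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}.
\]
The Aubin--Talenti function $W=(1+\frac{|x|^2}{d(d-2)})^{-\frac{d-2}2}$ solves $-\Delta W=W^p$. We write
\[
W_\ld=\ld^{-\frac{d-2}2}W(\cdot/\ld),\qquad \cW=\{e^{i\theta}W_\ld(\cdot-a):\theta\in\R,\ \ld>0,\ a\in\R^d\}.
\]
For $\mu=0$ the elements of $\cW$ are static solutions. For $\mu=1$ they approximate solitons of small mass: Lemma \ref{branch} gives, for small $\ld$, positive radial solutions $\Phi_\ld$ of
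\[
-\Delta\Phi_\ld+\Omega_\ld\Phi_\ld=\Phi_\ld^p+\mu\Phi_\ld^q
\]
with $\|\Phi_\ld-W_\ld\|_{\dot H^1}\to0$ as $\ld\to0$. If $\mu=0$ we set $\Phi_\ld=W_\ld$ and $\Omega_\ld=0$. In both cases Galilean boosts turn $e^{i\Omega_\ld t}\Phi_\ld$ into traveling waves.

For $\mu=0$, scattering below $W$ was proved by Kenig and Merle \cite{KM} for radial data in $3\le d\le5$. The general case is due to Killip and Visan \cite{KV} for $d\geq5$, to Dodson \cite{Dod} for $d=4$, and recently to Su and Zhao \cite{SZ3} and Chung and Han \cite{CH} for $d=3$. The study of the level $H^*(u)=H^*(W)$ was begun by Duyckaerts and Merle \cite{DM} and continued in \cite{LZ,CFR,SZ,CW,MMYZZ}. We shall use the following part of this theory.

\begin{theorem}[\cite{KV,SZ}]\label{known}
Let $d\geq5$, $\mu=0$, $H^*(u_0)\le H^*(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$. Then the solution with data $u_0$ is global and scatters in at least one time direction. If $H^*(u_0)<H^*(W)$, it scatters in both.
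\end{theorem}

For $\mu=1$, Soave \cite{Soave} constructed ground states of each mass $c$ below the mass-critical threshold. Their energy $m_c$ is less than $H^*(W)$. Luo \cite{Luo} proved that $m_c$ is the sharp threshold for scattering, assuming radial symmetry if $d=3$, and that $m_c\to H^*(W)$ as $c\to0$. Threshold solutions of a double critical equation in $d=4$ are studied in \cite{AMMZ}.

These theorems identify the first obstruction to scattering. The soliton resolution conjecture predicts more: a solution that is caught by this obstruction should split into a soliton and radiation. For the cubic NLS in $\R^3$ this follows from work of Schlag \cite{Schlag}, Beceanu \cite{Bec} and Nakanishi and Schlag \cite{NS}. For the energy-critical wave equation it is the theorem of Duyckaerts, Kenig and Merle \cite{DKM} on small type II solutions. For the energy-critical heat equation with $d\geq7$ it is due to Collot, Merle and Rapha\"el \cite{CMR}. For the energy-critical NLS, Nakanishi and Roy \cite{NR} showed that radial solutions in $\R^3$ slightly above the threshold scatter, blow up, or stay near $\cW$. To our knowledge, the asymptotic behavior in the last alternative has remained open for general data above the threshold, even under radial symmetry in the dimensions considered here.

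There are three difficulties. The linearized operator has no spectral gap, since its symmetry modes lie in the continuous spectrum. Embedded eigenvalues have to be excluded. Finally, the scale of the soliton may a priori drift to $0$ or $\infty$, as it does for solutions constructed in \cite{OP,Schmid} when $d=3$.

\subsubsection*{Main results}

Let $[0,T_+)$ be the maximal forward lifespan of a solution $u$. We call $u$ \emph{$\delta$-trapped} if
\[
\dist_{\dot H^1}(u(t),\cW)\le\delta\quad\text{for all }t\in[0,T_+),
\]
and if in addition $\|u\|_2\le\delta$ when $\mu=1$. No restriction is placed on the variation of the scale or the position.

\begin{theorem}\label{main}
Let $d\geq7$ and $\mu\in\{0,1\}$. There is $\delta>0$ such that every $\delta$-trapped solution of \eqref{NLS} has the following properties.
\begin{itemize}
\item[(i)] \textbf{Soliton resolution.} There are $u_+\in\cE$ and $C^1$ functions $\theta(t)\in\R$, $\ld(t)>0$ and $a(t),\xi(t)\in\R^d$ such that
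\begin{equation}\label{resolution}
\lim_{t\uparrow T_+}\big\|u(t)-e^{i\theta(t)+i\xi(t)\cdot(x-a(t))}\Phi_{\ld(t)}(x-a(t))-e^{it\Delta}u_+\big\|_{\cE}=0 .
\end{equation}
Moreover $\ld(t)^2=o(t)$ if $T_+=\infty$, and $\ld(t)^2=o(T_+-t)$ if $T_+<\infty$.
\item[(ii)] \textbf{Asymptotic stability.} If $d\geq9$, then $T_+=\infty$, and there are $\ld_+\in(0,\infty)$ and $\xi_+\in\R^d$ with
\[
\ld(t)\to\ld_+,\qquad\xi(t)\to\xi_+,\qquad a'(t)\to2\xi_+,\qquad\theta'(t)\to\Omega_{\ld_+}+|\xi_+|^2 .
\]
\end{itemize}
\end{theorem}

Under radial symmetry both dimensional restrictions improve by two.

\begin{theorem}\label{radial}
Let $d\geq5$ and $\mu=0$. There is $\delta>0$ such that every radial $\delta$-trapped solution satisfies Theorem \ref{main}(i) with $a=\xi=0$. If $d\geq7$, then $T_+=\infty$ and, for some constants $\theta_+\in\R$ and $\ld_+>0$,
\[
\lim_{t\to\infty}\|u(t)-e^{i\theta_+}W_{\ld_+}-e^{it\Delta}u_+\|_{\dot H^1}=0 .
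\]
\end{theorem}

We can now carry Theorem \ref{known} past the threshold.

\begin{theorem}\label{global}
Let $\mu=0$ and $d\geq5$. There is $\epsilon>0$ with the following property. Let $u$ be a solution, radial if $d\in\{5,6\}$, such that
\[
H^*(u)\le H^*(W)+\epsilon,\qquad\limsup_{t\uparrow T_+}\|\nabla u(t)\|_2^2\le\|\nabla W\|_2^2+\epsilon .
\]
Then either $u$ is forward global and scatters, or \eqref{resolution} holds. If $d\geq9$, or if $d\geq7$ and $u$ is radial, then $T_+=\infty$ in both cases, and in the second case the scale and velocity of the soliton converge.
\end{theorem}

Trapped solutions are plentiful: one real parameter suffices to trap any small perturbation of $W$.

\begin{proposition}\label{existence}
Let $d\geq7$. There is a radial Schwartz function $e_+$ such that the following holds for small $\rho>0$ and all $v\in\cE$ with $\|v\|_{\dot H^1}\le\rho^2$. If $\mu=0$, there is $b\in(-\rho,\rho)$ for which the solution with data $W+v+be_+$ is $C\rho$-trapped. If $\mu=1$, the same is true for the data $\ld_0^{-(d-2)/2}(W+v+be_+)(\cdot/\ld_0)$, for every sufficiently small $\ld_0$ and some $b=b(\ld_0)$.
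\end{proposition}

\begin{remark}
As $c\to0$, the ground states of \cite{Soave,Luo} approach $\cW$ in $\dot H^1$. Indeed, their virial vanishes and their energy is below $H^*(W)$, so by the Gagliardo--Nirenberg inequality they form an extremizing family for the Sobolev inequality, normalized like $W$. Lions' theorem \cite{Lions} then applies. Thus Theorem \ref{main} describes all solutions that stay near the threshold solitons of \cite{Luo} of small mass, with $\delta$ independent of $c$.
\end{remark}

\begin{remark}
We do not treat $d\le4$, non-radial solutions in $d=5,6$, or large mass when $\mu=1$. For non-radial solutions in $d=7,8$ we do not prove that $\ld(t)$ converges. The value $d=7$ in Theorem \ref{radial} is the first one for which $W\in\dot H^{-1}$, and it agrees with the threshold in \cite{CMR}.
\end{remark}

\subsubsection*{Roadmap for the proof}

The spectral input is Theorem \ref{spectral}: the linearization at $W$ has no nonzero real eigenvalue. After separation of variables, an eigenfunction would be positive near infinity. In the non-radial sectors this contradicts the positivity of the linearized energy. In the radial sector we pass to the sphere, where the adjoint problem has a convex solution that gives the contradiction. Comparison arguments for the separated system were used by Li and Yang \cite{LY} for the cubic NLS in $\R^3$.

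Next we prove an endpoint Strichartz estimate for the linearized flow in a moving frame. As in \cite{RS}, it is derived from a weighted $L^2$ estimate. We remove the symmetry modes by a damping term of finite rank, which makes the resolvent regular at zero energy. We then show that the localized Duhamel operator changes little in norm when the frame moves slowly, even if the total change of scale is unbounded. This step is modeled on Beceanu's treatment of moving potentials \cite{BecD}.

Only a priori estimates are needed for the nonlinear problem, so the low regularity of the nonlinearity causes no harm. The velocity is controlled by a local form of momentum conservation and the scale by a local form of mass conservation. The use of localized orthogonality conditions, followed by a correction of the scale, goes back to work of Gustafson, Nakanishi and Tsai on equivariant Schr\"odinger maps \cite{GNT}.

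\subsubsection*{Outline of the paper}

Sections \ref{sec spectral} and \ref{sec linear} contain the linear theory, and Section \ref{sec branch} constructs $\Phi_\ld$. Theorem \ref{main} is proved in Section \ref{sec main}, Theorem \ref{radial} in Section \ref{sec radial}, and Theorem \ref{global} and Proposition \ref{existence} in Section \ref{sec global}.

\subsection{Notations and definitions}

We put $\la f,g\ra=\mathrm{Re}\int f\bar g$, $\la y\ra=(1+|y|^2)^{1/2}$, $\Lambda=\frac{d-2}2+y\cdot\nabla$, and
\[
r=\tfrac{2d}{d-2},\qquad r'=\tfrac{2d}{d+2},\qquad\tilde r=\tfrac{2d}{d-4},\qquad\tilde r'=\tfrac{2d}{d+4}.
\]
Solutions are the usual strong solutions $u\in C(I;\cE)$ with $\nabla u\in L^2_{\mathrm{loc}}(I;L^r)$; see \cite{KV,Luo} for the local theory. If $T_+<\infty$, then $u$ cannot satisfy both $u\in L^\infty\cE$ and $\nabla u\in L^2L^r$ on $[0,T_+)$. We use the endpoint Strichartz estimate in its Lorentz form \cite[Thm.~10.1]{KT}: if $\varepsilon_t=i\Delta\varepsilon+f$, then
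\begin{equation}\label{str}
\|\nabla\varepsilon\|_{L^\infty L^2\cap L^2L^{r,2}}\lesssim\|\nabla\varepsilon(0)\|_2+\|\nabla f\|_{L^2L^{r'}+L^1L^2}.
\end{equation}
The Sobolev and H\"older inequalities in Lorentz spaces give, for $d\geq5$,
\begin{equation}\label{lorentz}
\|\nabla\eta\|_r+\|\eta\|_{\tilde r}+\|\la y\ra^{-2}\eta\|_2\lesssim\|\nabla\eta\|_{L^{r,2}}.
\end{equation}

Let $F(z)=|z|^{p-1}z$ and $G(z)=|z|^{q-1}z$. Their derivatives are taken in the real sense. We set $V=W^{p-1}\sim\la y\ra^{-4}$, $\cV=F'(W)$ and $\cL=-\Delta-\cV$. Then
\[
\cL(\eta_1+i\eta_2)=L_+\eta_1+iL_-\eta_2,\qquad L_+=-\Delta-pV,\qquad L_-=-\Delta-V .
\]
The following facts are classical; see \cite{Rey,DM,CFR}. One has $L_-\geq0$. The operator $L_+$ has exactly one negative direction and is nonnegative on functions orthogonal to all radial ones. Finally,
\begin{equation}\label{kernel}
\ker\cL\cap\dot H^1=\mathrm{span}\{iW,\Lambda W,\pt_1W,\dots,\pt_dW\}.
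\end{equation}
The index $k$ runs over the symbols $\theta,\ld,a_j,\beta_j$ with $1\le j\le d$. We write $k\neq\beta$ when $k$ is none of the $\beta_j$. The generators of the symmetries and the associated modes are
\[
\Gamma_\theta=i,\quad\Gamma_\ld=\Lambda,\quad\Gamma_{a_j}=\pt_j,\quad\Gamma_{\beta_j}=iy_j,\qquad Z_k=\Gamma_kW .
\]
Thus $\cL Z_k=0$ for $k\neq\beta$, and $i\cL Z_{\beta_j}=2Z_{a_j}$.

\section{Absence of embedded eigenvalues}\label{sec spectral}

\begin{theorem}\label{spectral}
Let $d\geq3$ and $\tau\in\R\setminus\{0\}$. If $f,g\in H^2(\R^d)$ satisfy
\begin{equation}\label{eig}
L_-g=-\tau f,\qquad L_+f=-\tau g,
\end{equation}
then $f=g=0$.
\end{theorem}

\begin{proof}
Suppose not. We may assume that $\tau>0$ and that the solution has the form $(f(\varrho)\Theta,g(\varrho)\Theta)$. Here $\varrho=|y|$, $\Theta$ is a real spherical harmonic of degree $\ell$, and $f,g$ are real. The functions $(\tilde f,\tilde g)=\varrho^{(d-1)/2}(f,g)$ satisfy
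\[
\tilde f''=\tau\tilde g+O(\varrho^{-2})\tilde f,\qquad\tilde g''=\tau\tilde f+O(\varrho^{-2})\tilde g .
\]
The limiting system has the simple characteristic roots $\pm\sqrt\tau$ and $\pm i\sqrt\tau$, and the perturbation is integrable at infinity. By Levinson's theorem \cite[Ch.~3, Thm.~8.1]{CL}, a solution that is square integrable at infinity is a multiple of one with
\[
(\tilde f,\tilde g)=e^{-\sqrt\tau\varrho}\big((1,1)+o(1)\big),
\]
whose derivative also decays exponentially. After a change of sign, $f$ and $g$ are therefore both positive for large $\varrho$.

\smallskip\emph{The case $\ell\geq1$.} Let $(\varrho_0,\infty)$ be the maximal interval on which $f,g>0$. If $\varrho_0=0$ or $g(\varrho_0)=0$, then $g\Theta1_{\varrho>\varrho_0}$ belongs to $H^1$. By \eqref{eig}, the quadratic form of $L_-$ on this function equals $-\tau\int_{\varrho>\varrho_0}fg\Theta^2<0$, which is impossible. Otherwise $f(\varrho_0)=0$, and the same argument contradicts $L_+\geq0$ in this sector.

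\smallskip\emph{The case $\ell=0$.} Define $z\in(-1,1]$ by $V=(1+z)^2/4$. This is the height function under stereographic projection, with $z=1$ at the origin and $z=-1$ at infinity. Let
\[
D=(1-z^2)\pt_z^2-dz\pt_z=\varpi^{-1}\pt_z\,(1-z^2)\varpi\,\pt_z,\qquad\varpi=(1-z^2)^{\frac{d-2}2},
\]
be the zonal Laplacian on $S^d$. A direct computation gives
\[
L_-(W\phi)=-\frac{(1+z)^2}{d(d-2)}WD\phi,\qquad L_+(W\psi)=-\frac{(1+z)^2}{d(d-2)}W(D+d)\psi .
\]
With $g=W\phi$, $f=W\psi$, $\nu=d(d-2)\tau$ and $\sigma=(1+z)^{-2}$, the system becomes
\begin{equation}\label{sphere}
D\phi=\nu\sigma\psi,\qquad(D+d)\psi=\nu\sigma\phi .
\end{equation}
The functions $\phi,\psi$ are smooth on $(-1,1]$ and positive near $-1$. They and their first derivatives vanish to infinite order at $-1$. Consequently
\[
n(z):=(1-z^2)^{\frac d2}\phi'(z)=\nu\int_{-1}^z\sigma\psi\varpi
\]
is positive near $-1$, and $n(1)=0$. Let $z_1\in(-1,1]$ be its first zero. Then $\phi>0$ on $(-1,z_1]$.

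Let $\Psi$ solve $(D+d)\Psi=\sigma$ on $(-1,z_1]$ with $\Psi(z_1)=0$. If $z_1<1$, we require $\Psi'(z_1)=0$. If $z_1=1$, we take the solution that is smooth at $1$, and then $\Psi'(1)=-\sigma(1)/d<0$. Differentiating the equation, we find
\[
\big((1-z^2)^{\frac{d+2}2}\Psi''\big)'=(1-z^2)^{\frac d2}\sigma'<0 .
\]
In both cases $(1-z^2)^{(d+2)/2}\Psi''$ takes the value $(1-z_1^2)^{d/2}\sigma(z_1)\geq0$ at $z_1$. So $\Psi$ is strictly convex on $(-1,z_1)$, and hence positive there. The same formula shows that $\Psi$ and $\Psi'$ grow at most polynomially at $-1$. Green's identity on $(-1,z_1)$ thus has no boundary terms, and \eqref{sphere} yields
\[
0=n(z_1)=\nu\int_{-1}^{z_1}\psi\,(D+d)\Psi\,\varpi=\nu\int_{-1}^{z_1}\Psi\,(D+d)\psi\,\varpi=\nu^2\int_{-1}^{z_1}\sigma\phi\Psi\varpi>0 .
\]
This contradiction completes the proof.
\end{proof}

\section{The linearized flow in a moving frame}\label{sec linear}

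Let $d\geq7$, and fix a nonzero radial function $\chi\geq0$ in $C_c^\infty$. Set $Y_k=c_k\chi Z_k$ for $k\neq\beta$, and $Y_{\beta_j}=c_\beta\,i\pt_jW$. By parity, the constants can be chosen so that $\la Z_k,Y_l\ra=\delta_{kl}$. Define
\begin{equation}\label{B}
\ell_k(\eta)=\la\eta,\cL(iY_k)+Y_k\ra,\qquad B\eta=i\cV\eta-\sum_k\ell_k(\eta)Z_k .
\end{equation}
The flow $\eta_s=i\Delta\eta+B\eta$ is the linearized flow, corrected along the modes $Z_k$ so that $\pt_s\la\eta,Y_k\ra=-\la\eta,Y_k\ra$.

Given $C^1$ functions $\theta$, $\ld>0$ and $a$ of $s\in[0,S]$, put
\[
A=-i\theta_s+\frac{\ld_s}\ld\Lambda+\frac{a_s}\ld\cdot\nabla,\qquad|A|=\sup_s\Big(|\theta_s|+\frac{|\ld_s|}\ld+\frac{|a_s|}\ld\Big).
\]
The substitution
\begin{equation}\label{frame}
\varepsilon(t,x)=e^{i\theta}\ld^{-\frac{d-2}2}\eta\Big(s,\frac{x-a}\ld\Big),\qquad dt=\ld^2ds,
\end{equation}
turns $\eta_s=i\Delta\eta+A\eta+f$ into the free equation with a source. It preserves every norm in \eqref{str}. Hence \eqref{str} holds for this equation, uniformly in $A$.

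\begin{proposition}\label{linear}
There are $\epsilon_0,C>0$, independent of $S$, with the following property. If $|A|\le\epsilon_0$ and $\eta\in C([0,S];\dot H^1)$ solves
\[
\eta_s=i\Delta\eta+A\eta+B\eta+f
\]
with $\nabla\eta\in L^2L^r$, then
\[
\|\nabla\eta\|_{L^2([0,S];L^{r,2})}\le C\big(\|\eta(0)\|_{\dot H^1}+\|\eta(S)\|_{\dot H^1}+\|\nabla f\|_{L^2L^{r'}+L^1L^2}\big).
\]
\end{proposition}

The term $\eta(S)$ accounts for the unstable mode. For the proof, let $w=\la y\ra^{-5/4}$, which lies in $L^d$. Let $\cX$ be the completion of $C_c^\infty$ in the norm $\|w\nabla\eta\|_2$. Let $\cY$ consist of the $f\in L^2$ for which $\|f\|_{\cY}=\|w^{-1}\nabla f\|_2$ is finite. The inequalities of Hardy, H\"older and Sobolev give
\begin{equation}\label{embed}
\|\la y\ra^{-9/4}\eta\|_2\lesssim\|\eta\|_{\cX}\lesssim\|\nabla\eta\|_r,\qquad\|f\|_2\lesssim\|\nabla f\|_{r'}\lesssim\|f\|_{\cY}.
\end{equation}
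Since $d\geq7$, we have $Z_k,\Delta Z_k\in\cY$ and $\la y\ra^{9/4}Y_k\in L^2$. Therefore $B:\cX\to\cY$ is bounded.

Extend $\theta,\ld,a$ by constants outside $[0,S]$. Let $\cD_A$ be the retarded Duhamel operator of $\pt_s-i\Delta-A$ on the whole line. By \eqref{str} and \eqref{embed}, it is bounded from $L^2(\R;\cY)$ to $L^2(\R;\cX)$.

\begin{lemma}\label{slow}
$\|\cD_A-\cD_0\|_{L^2\cY\to L^2\cX}\to0$ as $|A|\to0$, uniformly in $S$.
\end{lemma}

\begin{proof}
We have $\nabla\cD_A=\cD_A'\nabla$, where $\cD_A'$ is the Duhamel operator of a unitary propagator $\mathcal U_A(s,s')$. Writing primes for values at $s'$, its kernel is
\[
e^{i(\theta'-\theta)}\Big(\frac{\ld\ld'}{4\pi i(t-t')}\Big)^{\frac d2}\exp\frac{i|a+\ld y-a'-\ld'y'|^2}{4(t-t')} .
\]
We must show that $w(\cD'_A-\cD'_0)w$ is small on $L^2_{s,y}$. The endpoint Strichartz estimate gives $\|w_1\cD'_Aw_2\|\lesssim\|w_1\|_d\|w_2\|_d$. So we may replace $w$ by a fixed bounded function of compact support. Fix $L\geq1$, assume $|A|\le1/L$, and split the time integral into three parts.

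The part $s-s'<1/L$ has norm $O(1/L)$, by unitarity.

On the part $s-s'>L$ we have $\|w\,\mathcal U_A(s,s')w\|\lesssim(\ld\ld'/|t-t'|)^{d/2}$, a symmetric kernel. If $|s-s'|>L$, then $|t-t'|\geq e^{-2}L\ld^2$. Since $|\frac d{dt}\ld^2|=2|\ld_s|/\ld\le2$, it follows that $\ld'^2\lesssim|t-t'|$. Using $ds'=\ld'^{-2}dt'$ and $d\geq4$, we get
\[
\int_{|s-s'|>L}\Big(\frac{\ld\ld'}{|t-t'|}\Big)^{\frac d2}ds'\lesssim\ld^{\frac d2}\int_{|t-t'|\geq e^{-2}L\ld^2}|t-t'|^{-\frac d4-1}dt'\lesssim L^{-\frac d4}.
\]
By Schur's test this part has norm $O(L^{-d/4})$. The same bounds hold for $A=0$.

On the part $1/L\le s-s'\le L$, the quantities $\theta-\theta'$, $\ld/\ld'-1$, $(a-a')/\ld'$ and $(t-t')/\ld'^2-(s-s')$ tend to zero uniformly as $|A|\to0$. So the kernel converges to the free kernel, uniformly for $y,y'\in\operatorname{supp}w$. Let $|A|\to0$ and then $L\to\infty$.
\end{proof}

\begin{lemma}\label{frozen}
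The operator $I-\cD_0B$ is invertible on $L^2(\R;\cX)$.
\end{lemma}

\begin{proof}
Regard functions as $\R^2$-valued, write $J$ for multiplication by $i$, and complexify. In this proof $i$ is the new imaginary unit, and $\la\cdot,\cdot\ra$ is extended bilinearly. The Fourier transform in $s$ turns $\cD_0$ into multiplication by
\[
\cR(\tau)=\lim_{\epsilon\downarrow0}(\epsilon+i\tau-J\Delta)^{-1}.
\]
On the eigenspaces $J=\pm i$ we have $\cR(\tau)J=(-\Delta\pm\tau\mp i0)^{-1}$.

The operators $w(-\Delta-z)^{-1}w$ are compact on $L^2$. They are norm continuous up to the real axis from either side, including $z=0$, and tend to zero as $|z|\to\infty$; see \cite{Agmon,Yaf}. Since $\nabla$ commutes with the resolvent, $\cR(\tau)B$ is a continuous family of compact operators on $\cX$ that vanishes at infinity. By the Fredholm alternative and Plancherel's theorem, it suffices to show that $\eta=\cR(\tau)B\eta$ with $\eta\in\cX$ and $\tau\in\R$ forces $\eta=0$.

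Let $\cZ$ be the span of the $Z_k$. Such an $\eta$ satisfies
\begin{equation}\label{res}
(i\tau+J\cL)\eta=z,\qquad z:=-\sum_k\ell_k(\eta)Z_k\in\cZ .
\end{equation}
Pairing with $Y_k$ gives $(i\tau+1)\la\eta,Y_k\ra=0$. Hence $\la\eta,Y_k\ra=0$ for all $k$, and it is enough to prove that $\eta\in\cZ$.

\smallskip\emph{The case $\tau\neq0$.} The operator $J\cL$ is nilpotent on $\cZ$, so there is $z'\in\cZ$ with $(i\tau+J\cL)z'=z$. As $z',\Delta z'\in\cY$, we have $z'=\cR(\tau)(i\tau-J\Delta)z'$. Therefore $\eta'=\eta-z'$ satisfies
\[
\eta'=\cR(\tau)J\cV\eta',\qquad\la y\ra^{7/4}\cV\eta'\in L^2 .
\]
Since $\cV$ is real and symmetric, $\la\cV\eta',\overline{\eta'}\ra$ is real. Exactly one of the two resolvents above is taken in the continuous spectrum. So the Fourier transform of the corresponding component of $\cV\eta'$ has zero trace on the sphere of radius $|\tau|^{1/2}$. By Agmon's division theorem \cite[Thm.~3.2]{Agmon}, the resolvent then loses only one power of the weight. Thus $\eta'\in L^2$, and so $\eta'\in H^2$. The pair $(f,g)=(\eta'_1,i\eta'_2)$ solves \eqref{eig}, and Theorem \ref{spectral} gives $\eta'=0$.

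\smallskip\emph{The case $\tau=0$.} Now $B\eta\in L^2$, so $\eta\in\dot H^2\subset L^{\tilde r}$. By \eqref{res}, $Jz$ is orthogonal to the functions in \eqref{kernel}. Since $\la W,\Lambda W\ra\neq0$ and $\la y_jW,\pt_jW\ra\neq0$, this forces $z\in\mathrm{span}\{Z_{a_j}\}$. After subtracting a combination of the $Z_{\beta_j}$ from $\eta$, we obtain $\eta'\in\dot H^2$ with $\cL\eta'=0$. As $V\in L^{d/3}$, we have $\Delta\eta'\in L^{r'}$, and hence $\eta'\in\dot H^1$. By \eqref{kernel}, $\eta\in\cZ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By the two lemmas, $I-\cD_AB$ has a uniformly bounded inverse on $L^2(\R;\cX)$ if $\epsilon_0$ is small. Extend $\eta$ and $f$ by zero outside $[0,S]$. Then
\[
(I-\cD_AB)\eta=\cD_Af+\eta^0-\eta^S,
\]
where $\eta^{s_0}$ vanishes for $s<s_0$ and, for $s>s_0$, solves $\eta_s=i\Delta\eta+A\eta$ with data $\eta(s_0)$. By \eqref{str} and \eqref{embed}, $\|\eta\|_{L^2\cX}$ obeys the asserted bound. This controls $\nabla B\eta$ in $L^2L^{r'}$, and a second use of \eqref{str} finishes the proof.
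\end{proof}

\section{Solitons of small mass}\label{sec branch}

Let $d\geq7$ and $\alpha=d-\frac94$. In the next lemma $o(1)$ refers to $\kappa\to0$.

\begin{lemma}\label{branch}
For small $\kappa\geq0$ there are $\omega=\omega_\kappa\sim\kappa$ and positive radial solutions $P=P_\kappa$ of
\[
-\Delta P+\omega P=P^p+\kappa P^q,
\]
with $P_0=W$. They depend continuously on $\kappa$ in $C^2_{\mathrm{loc}}$, and are $C^1$ in $\kappa>0$. With $\dot P=\kappa\pt_\kappa P$, we have uniformly in $\kappa$
\begin{gather}
|\nabla^jP|\lesssim\la y\ra^{2-d-j}\quad(j\le2),\qquad|\nabla^j\dot P|\le o(1)\la y\ra^{-\alpha-j}\quad(j\le1),\label{P1}\\
|\nabla P|\lesssim P,\qquad\kappa P^{q-1}\le o(1)\la y\ra^{-4}.\label{P2}
\end{gather}
\end{lemma}

\begin{proof}
Let $E_\gamma$ be the space of real continuous radial functions with $\sup\la y\ra^\gamma|f|<\infty$. Note that $q\alpha>d$. Convolution with a kernel bounded by $|y|^{-\gamma}$, $0<\gamma<d$, therefore maps $E_{q\alpha}$ to functions bounded by $C\la y\ra^{-\gamma}$.

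The kernel of $(-\Delta+\omega)^{-1}$ is $K_\omega=|y|^{2-d}\varphi(\sqrt\omega|y|)$, where $\varphi>0$ decays exponentially and $\varphi'(t)=O(t)$ at $0$. So for $j\le1$,
\begin{equation}\label{Kb}
|\nabla^jK_\omega|\lesssim|y|^{2-d-j},\qquad|\nabla^j(K_\omega-K_0)|+|\nabla^j\omega\pt_\omega K_\omega|\lesssim\omega^{1/8}|y|^{-\alpha-j}.
\end{equation}
For $\omega\geq0$, consider the system
\[
P=K_\omega*(P_+^p+\kappa P_+^q),\qquad\la P-W,V\Lambda W\ra=0,
\]
in the unknowns $(P,\kappa)\in E_\alpha\times\R$, where $P_+=\max(P,0)$. It is $C^1$ in $(P,\kappa)$, continuous in $\omega\geq0$, and $C^1$ in $\omega>0$. Its linearization at $\omega=0$, $(P,\kappa)=(W,0)$ is Fredholm of index zero. An element $(h,\kappa)$ of the kernel satisfies $L_+h=\kappa W^q$. Since $\la W^q,\Lambda W\ra=-\frac2{d+2}\|W\|_{q+1}^{q+1}\neq0$, we get $\kappa=0$. Then $h=0$ by \eqref{kernel} and the constraint.

The implicit function theorem gives a branch $(P,\kappa)(\omega)$. By \eqref{Kb}, $\omega\pt_\omega(P,\kappa)\to0$ in $E_\alpha\times\R$ as $\omega\to0$. Pairing the differential equation with $\Lambda P$ gives
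\[
\omega\|P\|_2^2=\tfrac2{d+2}\kappa\|P_+\|_{q+1}^{q+1}.
\]
Hence $\kappa\sim\omega$, $P>0$ and $\omega\pt_\omega\kappa=(1+o(1))\kappa$. So $\kappa$ can be used as the parameter.

The bounds \eqref{P1} with $j\le1$ follow from the integral equation, its $\omega$-derivative and \eqref{Kb}. From $\omega K_\omega\lesssim|y|^{-d}$ and $\int\omega K_\omega=1$ we get $\omega P\lesssim\la y\ra^{-d}$. This gives the second bound in \eqref{P2}. Together with the radial ODE it also gives the bound for $\nabla^2P$. Finally, $P>0$ and $|\Delta P|\lesssim P$, so Harnack's inequality and interior estimates yield $|\nabla P|\lesssim P$.
\end{proof}

For $\mu\in\{0,1\}$ we now define
\[
\kappa=\mu\ld^{4/d},\qquad\Phi_\ld=\ld^{-\frac{d-2}2}P_\kappa(\cdot/\ld),\qquad\Omega_\ld=\ld^{-2}\omega_\kappa .
\]
The bounds \eqref{P1} will be combined with
\begin{alignat}{2}
&\la y\ra^{-\alpha}\in L^{r'},\quad\la y\ra^{-\alpha-1}\in L^{\tilde r'},\quad\la y\ra^{3-d}\in L^2&&\qquad(d\geq7),\label{int7}\\
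&\la y\ra^{-\alpha}\in L^{\tilde r'},\quad\la y\ra^{3-d}\in L^{r'}&&\qquad(d\geq9).\label{int9}
\end{alignat}

\section{Proof of Theorem \ref{main}}\label{sec main}

Let $u$ be $\delta$-trapped. In this section $o(1)$ denotes quantities that tend to zero with $\delta$, uniformly in $u$ and in time. We write $P=P_\kappa$, $\cN=F+\kappa G$ and $\cL_\kappa=-\Delta+\omega-\cN'(P)$, and we set
\[
Z^\kappa_k=\Gamma_kP\quad(k\neq\ld),\qquad Z_\ld^\kappa=\Lambda P-\tfrac4d\dot P,\qquad Y_k^\kappa=Y_k\quad(k\neq\beta),\qquad Y^\kappa_{\beta_j}=c_\beta\,i\pt_jP .
\]
The matrix $\la Z_k^\kappa,Y_l^\kappa\ra$ is diagonal and tends to the identity as $\kappa\to0$.

\subsubsection*{Step 1: Modulation}

We decompose
\[
u(t,x)=e^{i\theta}\ld^{-\frac{d-2}2}U\Big(\frac{x-a}\ld\Big),\qquad U=R+\eta,\qquad R=e^{i\beta\cdot y}P,\qquad\eta=e^{i\beta\cdot y}\zeta,
\]
and choose $(\theta,\ld,a,\beta)$ so that
\begin{equation}\label{orth}
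\la\zeta,Y_k^\kappa\ra=0\quad\text{for all }k,\qquad\|\eta\|_{\dot H^1}+|\beta|+\kappa=o(1).
\end{equation}
To see that this is possible, start from a point of $\cW$ within $2\delta$ of $u(t)$. If $\mu=1$, its scale is $O(\|u\|_2)$, so $\kappa=o(1)$. By \eqref{P1} and \eqref{int7}, the functions $\Gamma_l^*Y_k^\kappa$ and $\kappa\pt_\kappa Y_k^\kappa$ are bounded in $L^{r'}$. Hence the conditions are $C^1$ in the rescaled parameters, with Jacobian close to a diagonal matrix with entries $\pm1$. The implicit function theorem gives locally unique parameters. They are $C^1$ in time, because $u$ is $C^1$ with values in the dual of $\cE$.

Let $ds=\ld^{-2}dt$, so that $s$ ranges over an interval $[0,S_+)$, and let $\xi=\beta/\ld$. Put
\[
m_\theta=\omega-\theta_s-|\beta|^2+\beta\cdot\frac{a_s}\ld,\qquad m_\ld=\frac{\ld_s}\ld,\qquad m_a=\frac{a_s}\ld-2\beta,\qquad m_\beta=-\ld\xi_s .
\]
From $U_s=i\Delta U+i\cN(U)+AU$ we compute
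\begin{align}
\eta_s&=i\Delta\eta+A\eta+i\big[\cN(R+\eta)-\cN(R)\big]+e^{i\beta\cdot y}\sum_km_kZ_k^\kappa,\label{eta}\\
\zeta_s&=-i\cL_\kappa\zeta+iN+\sum_km_k(Z_k^\kappa+\Gamma_k\zeta),\nonumber
\end{align}
where $N=\cN(P+\zeta)-\cN(P)-\cN'(P)\zeta$. Let $Y=Y(\kappa)\in H^1$ be such that $Y$, $\Delta Y$, $\Gamma_k^*Y$ and $\kappa\pt_\kappa Y$ lie in $L^{r'}$. Then
\begin{equation}\label{test}
\pt_s\la\zeta,Y\ra=\la\zeta,\cL_\kappa(iY)\ra+\la iN,Y\ra+\sum_km_k\big(\la Z_k^\kappa,Y\ra+\la\zeta,\Gamma_k^*Y\ra\big)+\tfrac4dm_\ld\la\zeta,\kappa\pt_\kappa Y\ra .
\end{equation}

\subsubsection*{Step 2: Estimates for the parameters}

Define
\[
h(s)=\|\nabla\eta(s)\|_{L^{r,2}},\qquad h_0(s)=\|\la y\ra^{-2}\eta(s)\|_2\lesssim\min\big(h(s),\|\eta(s)\|_{\dot H^1}\big).
\]
By \eqref{str}, $h\in L^2_{\mathrm{loc}}([0,S_+))$. As $1<q<p\le2$, we have $|N|\lesssim(P^{p-2}+\kappa P^{q-2})|\zeta|^2$. Hence \eqref{P1} and \eqref{P2} give
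\begin{equation}\label{N}
|\la iN,Y\ra|\lesssim h_0^2\qquad\text{whenever }|Y|\lesssim P .
\end{equation}

Apply \eqref{test} with $Y=Y_k^\kappa$. The left side vanishes, and the pairings $\la\zeta,\Gamma_l^*Y\ra$ and $\la\zeta,\kappa\pt_\kappa Y\ra$ are $o(1)$. The function $\cL_\kappa(iY_k^\kappa)$ has fixed compact support if $k\neq\beta$, and it is zero if $k=\beta_j$. It follows that
\begin{equation}\label{m1}
|m|\lesssim h_0,\qquad|A|=o(1),\qquad m_k=-\la\eta,\cL(iY_k)\ra+o(1)h\quad(k\neq\beta).
\end{equation}
Moreover $e^{i\beta\cdot y}Y_k^\kappa-Y_k$ is $o(1)$ in $L^{\tilde r'}$, by \eqref{int7} and dominated convergence. So \eqref{orth} and \eqref{lorentz} give $\la\eta,Y_k\ra=o(1)h$. Therefore
\begin{equation}\label{m2}
m_k+\ell_k(\eta)=o(1)h\quad(k\neq\beta),\qquad\ell_{\beta_j}(\eta)=o(1)h .
\end{equation}
For $Y=Y_{\beta_j}^\kappa$, the functions $\kappa\pt_\kappa Y$ and $\Gamma_l^*Y$ with $l\neq\beta$ are bounded in $L^{\tilde r'}$. Their pairings with $\zeta$ are thus $O(h)$. After absorbing the terms $o(1)|m_\beta|$, we obtain from \eqref{test} the better bound
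\begin{equation}\label{m3}
|m_\beta|\lesssim h^2 .
\end{equation}

\subsubsection*{Step 3: The Strichartz bound}

Write \eqref{eta} as $\eta_s=i\Delta\eta+A\eta+B\eta+f_1+f_2+f_3$, where
\begin{align*}
f_1&=i\big[\cN(R+\eta)-\cN(R)-\cV\eta\big],\\
f_2&=\sum_{k\neq\beta}m_ke^{i\beta\cdot y}Z_k^\kappa+\sum_k\ell_k(\eta)Z_k,\qquad f_3=e^{i\beta\cdot y}\sum_jm_{\beta_j}Z^\kappa_{\beta_j}.
\end{align*}
We claim that
\begin{equation}\label{sources}
\|\nabla f_1\|_{r'}+\|\nabla f_2\|_{r'}\le o(1)h,\qquad\|f_3\|_{H^1}\lesssim h^2 .
\end{equation}
The bound for $f_3$ follows from \eqref{m3}, since $yP$ is bounded in $H^1$. For $k\neq\beta$, the difference $e^{i\beta\cdot y}Z_k^\kappa-Z_k$ is $o(1)$ in $W^{1,r'}$, by \eqref{P1} and \eqref{int7}. So the bound for $f_2$ follows from \eqref{m1} and \eqref{m2}.

For $f_1$, we first write
\begin{align*}
\nabla\big[F(R+\eta)-F(R)-\cV\eta\big]={}&\big[F'(R+\eta)-F'(W)\big]\nabla\eta+\big[F''(R)\nabla R-F''(W)\nabla W\big]\eta\\
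&+\big[F'(R+\eta)-F'(R)-F''(R)\eta\big]\nabla R .
\end{align*}
The first bracket on the right is $o(1)$ in $L^{d/2}$, since $F':L^r\to L^{d/2}$ is continuous. Next, $|\nabla R|\lesssim P$. So the second bracket is bounded by $C\la y\ra^{-4}$, and it is $o(1)$ in $L^{d/3}$ by dominated convergence. By \eqref{lorentz}, these two terms are $o(1)h$ in $L^{r'}$. Considering $|\eta|\le P/2$ and $|\eta|>P/2$ separately, we bound the last term by a multiple of
\[
P^{p-1}|\eta|\min(1,|\eta|/P)\lesssim\la y\ra^{-3}|\eta|^{\frac{p-1}4}|\eta| .
\]
The three factors lie in $L^{2d/5}$, $L^{2d}$ and $L^{\tilde r}$. Their product has $L^{r'}$-norm at most $C\|\eta\|_r^{(p-1)/4}h$.

For the mass-critical term we use
\[
\kappa\big|\nabla[G(R+\eta)-G(R)]\big|\lesssim\kappa|U|^{4/d}|\nabla\eta|+\kappa P^{q-1}|\eta| .
\]
If $\mu=1$, then $\kappa\|U\|_2^{4/d}=\|u\|_2^{4/d}=o(1)$. Together with \eqref{P2}, this proves \eqref{sources}.

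Proposition \ref{linear} now gives, for every $S<S_+$,
\[
\|h\|_{L^2(0,S)}\le o(1)+o(1)\|h\|_{L^2(0,S)}+C\|h\|_{L^2(0,S)}^2 .
\]
By continuity in $S$,
\begin{equation}\label{hL2}
\|h\|_{L^2(0,S_+)}=o(1).
\end{equation}

\subsubsection*{Step 4: Proof of (i)}

Let $\varepsilon$ be given by \eqref{frame}. It is the difference between $u$ and the soliton in \eqref{resolution}. By \eqref{sources} and \eqref{hL2}, it solves the free equation with a source whose gradient lies in $L^2L^{r'}+L^1L^2$ on $[0,T_+)$. Hence $e^{-it\Delta}\varepsilon(t)$ converges in $\dot H^1$ as $t\uparrow T_+$.

If $\mu=1$, we also need convergence in $L^2$. The source in \eqref{eta} is bounded by a multiple of
\[
\big(|\eta|^{p-1}+\kappa|\eta|^{q-1}\big)|\eta|+\la y\ra^{-4}|\eta|+\sum_{k\neq\beta}|m_k||Z_k^\kappa|+|f_3| .
\]
The two middle terms are $O(h)$ in $L^{r'}$, and the last is $O(h^2)$ in $L^2$. Since $\ld\le1$, in the original variables they belong to $L^2L^{r'}+L^1L^2$. The first term becomes $(|\varepsilon|^{p-1}+|\varepsilon|^{q-1})|\varepsilon|$, whose $L^{r'}$-norm is $o(1)\|\varepsilon\|_r$. The Strichartz estimate at the $L^2$ level therefore gives $\varepsilon\in L^2L^r$, and then convergence of $e^{-it\Delta}\varepsilon(t)$ in $L^2$. This proves \eqref{resolution}.

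Next, $S_+=\infty$. Otherwise $\ld$ stays between positive constants by \eqref{m1}. Then $T_+<\infty$, and $\nabla u\in L^2L^r$ on $[0,T_+)$ by \eqref{hL2}. This contradicts maximality.

For $\varphi\in C_c^\infty$, the function $\la\eta(s),\varphi\ra$ is square integrable by \eqref{hL2} and Lipschitz by \eqref{eta}. So it tends to zero. By Rellich's theorem and \eqref{m1},
\begin{equation}\label{weak}
\eta(s)\rightharpoonup0\ \text{ in }\dot H^1,\qquad h_0(s)\to0,\qquad m(s)\to0\qquad(s\to\infty).
\end{equation}
In particular $\frac d{dt}\ld^2=2m_\ld\to0$. If $T_+<\infty$, then $S_+=\infty$ also forces $\ld\to0$. The assertions about $\ld^2$ follow.

\subsubsection*{Step 5: Proof of (ii)}

Let $d\geq9$. By \eqref{int9} we may take $Y=P$ in \eqref{test}. We have $\cL_\kappa(iP)=0$ and $\la Z_k^\kappa,P\ra=0$ for $k\neq\ld$, while
\[
c(\ld):=-\la Z_\ld^\kappa,P\ra=\|W\|_2^2+o(1).
\]
The functions $\dot P$ and $\Gamma_k^*P$ with $k\neq\beta$ are bounded in $L^{\tilde r'}$, and $yP$ is bounded in $L^{r'}$. So \eqref{N}, \eqref{m1} and \eqref{m3} give
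\[
\Big|\pt_s\Big(\la\zeta,P\ra+\int_{\ld(0)}^{\ld(s)}c(\ld)\frac{d\ld}\ld\Big)\Big|\lesssim h^2 .
\]
The right side is integrable. The functions $R$ form a precompact set in $L^{r'}$, so $\la\zeta,P\ra=\la\eta,R\ra\to0$ by \eqref{weak}. Hence $\log\ld$ has a finite limit, and $T_+=\int_0^\infty\ld^2ds=\infty$. By \eqref{m3}, $\xi_s=-m_\beta/\ld$ is integrable, so $\xi$ converges. The limits of $a'$ and $\theta'$ follow from $m\to0$. \qed

\section{Radial solutions}\label{sec radial}

We prove Theorem \ref{radial}. Let $\mu=0$ and let $u$ be radial. We work with radial functions and keep only the indices $\theta$ and $\ld$. Thus $a=\beta=0$, $R=P=W$ and $\zeta=\eta$.

\subsubsection*{Step 1: Soliton resolution for $d\geq5$}

The first inequality in \eqref{embed} needs only $\frac54<\frac{d-2}2$. The modes $Z_\theta,Z_\ld$ belong to $\cY\cap H^2$ for $d\geq5$, and the test functions $Y_\theta,Y_\ld$ have compact support. So the proof of Proposition \ref{linear} applies unchanged to radial functions for $d\geq5$.

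In Steps 1--4 of Section \ref{sec main}, Lemma \ref{branch} and \eqref{int7} are no longer needed, and $f_3=0$. The only other use of the dimension was the inequality $p\le2$. This settles $d\geq6$.

For $d=5$ we have $p=\frac73$, and two changes are required. First, $|N|\lesssim W^{p-2}|\eta|^2+|\eta|^p$. We therefore add $\|\eta\|_{L^p(\operatorname{supp}\chi)}$ to $h_0$. Then \eqref{N} holds for $Y_\theta$ and $Y_\ld$, and $h_0$ retains the properties used above. Second, the last term in the expansion of $\nabla f_1$ has the additional contribution $|\eta|^{p-1}|\nabla W|$ on the set $\{|\eta|>W/2\}$. This is $O(|\eta|^p/|y|)$. By Hardy's inequality in $L^r$, its $L^{r'}$-norm is at most $C\|\eta\|_r^{p-1}h=o(1)h$. The rest of the argument is the same.

\subsubsection*{Step 2: Convergence of the parameters for $d\geq7$}

Now $W$ and $\Lambda W$ belong to $L^{r'}$, so $Y=W$ and $Y=i\Lambda W$ are admissible in \eqref{test}. Both satisfy $\cL(iY)=0$. We obtain
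\begin{equation}\label{radmass}
\|W\|_2^2\,m_l=-\pt_s\la\eta,Y\ra+O(h^2)+\sum_km_k\la\eta,\Gamma_k^*Y\ra,
\end{equation}
with $l=\ld$ for the first choice and $l=\theta$ for the second. By \eqref{weak}, $\la\eta,Y\ra\to0$. It therefore suffices to show that
\begin{equation}\label{improper}
\int_0^\infty m_k\la\eta,\varphi\ra\,ds\quad\text{converges as an improper integral}
\end{equation}
for every smooth radial $\varphi$ with $|\nabla^j\varphi|\lesssim\la y\ra^{2-d-j}$ for all $j$. For $d=7,8$ the integrand is not controlled by $h^2$, so we integrate by parts at each spatial scale.

Use a smooth dyadic partition of unity to write $\varphi=\sum_K\varphi_K$, where $K\geq1$ is dyadic and $\varphi_K$ is supported in $\la y\ra\sim K$. Let $n_K=\la\eta,\varphi_K\ra$. Since $d\geq7$, we have $\|\varphi_K\|_{\tilde r'}\lesssim K^{1/2}$ and $\|\varphi_K\|_{r'}\lesssim K^{-1/2}$. Also,
\[
|\la iN,\varphi_K\ra|\lesssim\int_{\la y\ra\sim K}\la y\ra^{-4}|\eta|^2\lesssim K^{-1}h .
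\]
Hence \eqref{test} and $|m|\lesssim h$ give
\[
|n_K|\lesssim\min(K^{1/2}h,K^{-1/2}),\qquad|\pt_sn_K|\lesssim K^{-1/2}h .
\]

Next apply \eqref{test} with $Y=W$ and $Y=i\Lambda W$, smoothly truncated at a large radius $L$. Then $\cL(iY)$ is supported in $|y|\sim L$ and has $L^{\tilde r'}$-norm $O(L^{-3/2})$. The functions $Y$ and $\Gamma_k^*Y$ have $L^{\tilde r'}$-norm $O(L^{1/2})$. We find
\[
m_k=\pt_s\nu_L+O(L^{-3/2}h+L^{1/2}h^2),\qquad|\nu_L|\lesssim\min(L^{1/2}h,1),
\]
where $\nu_L$ is a multiple of $\la\eta,Y\ra$. Choose $L$ to be a large fixed multiple of $K^{1/2}$ and integrate by parts. For $s_1<s_2$ this gives
\[
\Big|\int_{s_1}^{s_2}m_kn_K\,ds\Big|\lesssim|n_K(s_1)|+|n_K(s_2)|+K^{-1/4}\int_{s_1}^{s_2}h^2\,ds .
\]
Sum over $K$. By \eqref{weak} and dominated convergence, $\sum_K|n_K(s)|\to0$. Together with \eqref{hL2}, this proves \eqref{improper}.

Since $m_\ld=\pt_s\log\ld$ and $m_\theta=-\theta_s$, \eqref{radmass} shows that $\log\ld$ and $\theta$ converge. In particular $T_+=\infty$. \qed

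\section{Dynamics slightly above the threshold}\label{sec global}

We need the Palais--Smale condition of Killip and Visan. It is formulated in \cite{KV} at the critical kinetic energy, which by the main theorem of that paper is $\|\nabla W\|_2^2$. Write $\mathcal S_I(u)$ for the norm of $u$ in $L^{2(d+2)/(d-2)}(I\times\R^d)$.

\begin{proposition}[{\cite[Prop.~3.1]{KV}}]\label{PS}
Let $d\geq5$ and $\mu=0$. Let $u_n$ be solutions on intervals $I_n\ni t_n$ with
\[
\limsup_n\sup_{I_n}\|\nabla u_n\|_2\le\|\nabla W\|_2 .
\]
Suppose that $\mathcal S_{I_n\cap\{t\le t_n\}}(u_n)\to\infty$ and $\mathcal S_{I_n\cap\{t\geq t_n\}}(u_n)\to\infty$. Then a subsequence of $u_n(t_n)$ converges in $\dot H^1$ modulo phase, translation and scaling.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{global}]
Fix $\delta$ as in Theorems \ref{main} and \ref{radial}. It suffices to show that, for small $\epsilon$, a solution that satisfies the hypotheses and does not scatter is $\delta$-trapped after a time translation.

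Suppose this fails for solutions $u_n$ with $\epsilon=1/n$. After translating in time, $\|\nabla u_n\|_2^2\le\|\nabla W\|_2^2+2/n$ on the forward lifespan $[0,T_n)$, and $\mathcal S_{[0,T_n)}(u_n)=\infty$. We can choose $t_n<T_n$ with
\[
\mathcal S_{[0,t_n]}(u_n)\geq n,\qquad\dist_{\dot H^1}(u_n(t_n),\cW)>\delta .
\]
By Proposition \ref{PS}, a subsequence of $u_n(t_n)$ converges modulo symmetries to some $U_0$. This limit satisfies
\[
H^*(U_0)\le H^*(W),\qquad\|\nabla U_0\|_2\le\|\nabla W\|_2,\qquad U_0\notin\cW .
\]
By the stability theory in \cite{KV}, the solution with data $U_0$ scatters in neither time direction. Theorem \ref{known} then forces $\|\nabla U_0\|_2=\|\nabla W\|_2$. The energy bound now makes $U_0$ an extremizer of the Sobolev inequality with the norm of $W$. Thus $U_0\in\cW$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
By \cite{DM,LZ,CFR}, there are $\gamma>0$ and radial Schwartz functions $e_\pm$ with
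\[
-i\cL e_\pm=\pm\gamma e_\pm,\qquad\la e_+,ie_-\ra\neq0 .
\]
They satisfy $\la Z_k,ie_\pm\ra=0$. The form $\la\cL\cdot,\cdot\ra$ is a compact perturbation of the $\dot H^1$ form. It has one negative direction, and it has signature $(1,1)$ on the span of $e_\pm$. By \eqref{kernel}, it is coercive on the subspace where $\la\eta,ie_\pm\ra=0$ and $\la\eta,Y_k\ra=0$ for $k\neq\beta$.

Let $\mu=0$ and $|b|\le\rho$. As long as the solution is within $\delta$ of $\cW$, we use the decomposition \eqref{orth} and set
\[
b_\pm=\la\zeta,ie_\mp\ra/\la e_\pm,ie_\mp\ra .
\]
We have $H^*(R)=H^*(W)+\frac12|\beta|^2\|W\|_2^2$. By \eqref{orth}, the derivative of $H^*$ at $R$ in the direction $\eta$ is $|\beta|^2\la W,\zeta\ra$. Since $H^*(u)=H^*(W)+O(\rho^2)$, Taylor expansion and coercivity give
\begin{equation}\label{coer}
\|\eta\|_{\dot H^1}+|\beta|\lesssim\rho+|b_+|+|b_-| .
\end{equation}
So the solution remains within $C\rho$ of $\cW$ while $|b_\pm|\le2\rho$. During this time, \eqref{test} and the bound $|N|\lesssim|\zeta|^p$ give, as $\rho\to0$,
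\begin{equation}\label{ode}
\pt_sb_\pm=\pm\gamma b_\pm+o(\rho),\qquad b_+(0)=b+o(\rho),\qquad b_-(0)=o(\rho).
\end{equation}
Hence $|b_-|$ stays below $\rho/2$, and $|b_+|$ can cross the level $\rho/2$ only transversally and upwards.

Let $I_\pm$ be the set of $b\in[-\rho,\rho]$ for which $|b_+|\geq\rho/2$ at some time in the lifespan, with $\pm b_+>0$ at the first such time. These two sets are disjoint and relatively open, and $\pm\rho\in I_\pm$. By connectedness, some $b$ lies in neither. For this $b$, \eqref{coer} shows that the solution is $C\rho$-trapped.

Finally let $\mu=1$. The mass of the data tends to zero with $\ld_0$. Therefore $\kappa$, $\|P-W\|_{\dot H^1}$ and $H(u)-H^*(u)$ tend to zero, uniformly as long as $u$ is within $\delta$ of $\cW$. For small $\ld_0$ the additional errors are $O(\rho^2)$. So \eqref{coer} and \eqref{ode} remain valid, and the same argument applies.
\end{proof}

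\end{document}
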